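# A crystalline phase for a radial pair potential in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct radial, stable, integrable pair potentials for identical particles in $\mathbb R^2$ that crystallize at positive temperature. On an open set of temperatures and chemical potentials, every translation-invariant Gibbs state is a mixture of periodic Gibbs states concentrated near triangular lattices. There is no reference lattice, and no defect is forbidden.

## 1. Introduction

The positive-temperature crystallization problem asks whether particles in $\mathbb R^d$, $d\ge2$, with a Euclidean-invariant pair potential can have periodic Gibbs states that break the Euclidean symmetry [1, 2]. We give an affirmative answer for $d=2$, within Ruelle's class of stable, tempered potentials.

### Previous results

At zero temperature, crystallization is known for several planar potentials [3, 4]. A proof for the $1/r$ interaction was recently announced [5]. At positive temperature, the closest results are the following.

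- Heydenreich, Merkl and Rolles [6] proved orientational order for particles labelled by a reference lattice, with isolated vacancies. Aumann [7] removed the labels and allowed dislocations, but needed a defect penalty that diverges with the volume.
- Bauerschmidt et al. [8] and Giuliani and Theil [9] proved order in the presence of dislocations for three-dimensional models of linearized elasticity.
- One-dimensional and quasi-one-dimensional jellium break translation symmetry [10, 11]. Their interactions are not integrable.
- Israel's convexity method [12] produces long-range interactions with ordered states, non-constructively and at a prescribed temperature. It does not directly give crystals for radial pair potentials, because the angular average of a crystal's pair correlation tends to a constant.
- Liquid–vapour transitions are known with four-body forces [13] and with a pair interaction tied to a grid [14]. Hard disks have a phase transition in the hyperbolic plane [15].
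- In 2026, OpenAI [16] constructed stable, tempered, radial pair potentials in $\mathbb R^3$ whose free energy has a first-order singularity at one temperature. That result does not assert symmetry breaking.

To my knowledge, neither translational nor rotational symmetry breaking was known at positive temperature for any stable, tempered, radial pair potential in $\mathbb R^d$, $d\ge 2$.

### The result

Let $\phi_0$ be any function with these properties:

- $\phi_0=+\infty$ on $[0,0.99]$, and $\phi_0$ is smooth on $(0.99,\infty)$;
- $\phi_0(r)=1/(r-0.99)$ for $r$ just above $0.99$, and $\phi_0(r)=0$ for $r\ge1.1$;
- $\phi_0\ge-1$, with equality only at $r=1$.

Throughout, a *lattice* is a rigid image of the triangular lattice of spacing one.

**Theorem.** *Let $\frac12<a<1$. There is an explicit smooth radial function $\phi_1$ with*
$$|\phi_1(x)|\le C(1+|x|)^{-3/2-a}$$
*such that the following holds. For every $\alpha>0$ and $\varsigma\in(0,\frac14)$ there is $\kappa_0>0$ with this property. Take the pair potential $\phi_0+\alpha\phi_1$, at inverse temperature $\beta$ and activity $e^{\beta\mu}$, where*
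$$\mu=-3-\tfrac\alpha2\phi_1(0)+\kappa,\qquad 0<\kappa\le\kappa_0,\qquad \beta\ge\kappa^{-3}.$$
*Then for every ergodic translation-invariant Gibbs state $\nu$ there are a lattice $\Gamma\ni0$ and a Gibbs state $\nu_0$ such that:*

1. *The translations preserving $\nu_0$ are exactly those in $\Gamma$, and $\nu$ is the average of the translates of $\nu_0$ over $\mathbb R^2/\Gamma$.*
2. *Under $\nu_0$, each site of $\Gamma$ has a particle within distance $\varsigma$ with probability at least $1-\varsigma$. The expected number of other particles per cell is at most $\varsigma$.*
3. *No rotation through an angle outside $\frac\pi3\mathbb Z$ preserves $\nu$ or $\nu_0$.*

In particular, no extremal Gibbs state is translation invariant. At small activity the Gibbs state is unique [17], so for every large $\beta$ the system has a symmetry-breaking transition as $\mu$ varies.

The tail $\alpha\phi_1$ is integrable and may be arbitrarily weak, but it is specially designed and decays slowly. Some slow decay is necessary in the plane, where rapidly decaying potentials preserve translation symmetry [18, 19]. The theorem does not cover three dimensions or the Lennard-Jones potential.

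### Method

The key idea comes from [6]: a rigidity estimate with a scale-independent constant turns an energy–entropy comparison into long-range order. There, the Friesecke–James–Müller estimate [20] is applied to a deformation map. Unlabelled particles have no deformation map, so we prove a substitute for density waves (Section 3).

One comparison is not enough, because polycrystals with large grains have very small energy density. We therefore repeat it at every scale. Force balance (Section 4) prevents the errors from accumulating (Section 6).

Several other ideas are borrowed. The potential is designed in Fourier space, as in [21]. Triangular patterns are selected by a three-wave resonance, as in [22]. We also use the Fefferman–Zygmund bilinear estimate for the circle, Mermin's integration by parts, Campanato iteration, Widman's hole filling, and a John–Nirenberg stopping argument.

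## 2. The potential and notation

Constants in $\lesssim$ and $O(\cdot)$ may depend on $a,\alpha,\phi_0$ and fixed cutoff profiles. They never depend on $\beta$, $\kappa$, the scale or the configuration. Write $B_r=B(0,r)$, and let $\langle u\rangle_r$ be the average of $u$ over $B_r$. Unmarked norms are $L^2$ norms. We identify kernels with convolution operators. The scales $L=2^\ell$ and $\lambda$ are powers of two, at least $1$.

### Density waves

Put $\rho_0=2/\sqrt3$, $q=4\pi/\sqrt3$ and $t(p)=\big||p|-q\big|$. Choose a real radial $\chi$ with $\hat\chi\in C_c^\infty(\{t<q/200\})$ and $\hat\chi=1/\rho_0$ on $\{t=0\}$. For a $0.99$-separated configuration $X$, viewed as a counting measure, set
$$f=\chi*X .$$
This function and each of its derivatives are bounded, uniformly in $X$. A lattice $\Gamma\ni x_0$ gives
$$f_\Gamma(x)=\sum_{G\in\mathcal G}e^{iG\cdot(x-x_0)},\qquad \mathcal G=\{\pm G_1,\pm G_2,\pm G_3\},$$
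where $|G_i|=q$ and $G_1+G_2+G_3=0$. In Fourier computations we take $x_0=0$, which only removes constant phases. Define
$$\operatorname{dev}(x,r)=\min_\Gamma\frac1{|B_r|}\int_{B(x,r)}(f-f_\Gamma)^2 .$$

For a ball $B$ of radius $r\ge r_0$, where $r_0$ is a fixed large power of two,
$$\sup_B|f_\Gamma-f_{\Gamma'}|^2\lesssim |B|^{-1}\int_B|f_\Gamma-f_{\Gamma'}|^2. \tag{2.1}$$
To see this, match the wave vectors by a rotation through an angle $|\vartheta|\le\pi/6$. Let $\Delta$ be the minimum of $1$ and the sum of $r|\vartheta|$ and the absolute phase differences at the centre. The six differences of matched waves are $O(\Delta)$ on $B$, and their mean squares sum to $\gtrsim\Delta^2$. Their cross terms average to $O(\Delta^2/r)$ by oscillation.

### The tail

Let $\psi>0$ be an even Schwartz function on $\mathbb R$ with $\operatorname{supp}\hat\psi\subset[-1,1]$. For example, convolve a band-limited square with a Gaussian. For $j\ge0$ define
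$$\hat m_j(p)=2^j(|p|^2-q^2)\big[\psi(2^j(|p|-q))+\psi(2^j(|p|+q))\big],\qquad K_j=m_j*m_j,$$
and set
$$\phi_1=2\,\chi*\chi*\sum_{j\ge0}2^{-aj}K_j .$$

By Paley–Wiener, $m_j$ is supported in $\overline{B_{2^j}}$. Also $m_jf_\Gamma=0$ for every lattice $\Gamma$. From the definition,
$$|\nabla^l\hat m_j|\lesssim_l 2^{jl}(1+2^jt)^{-10},\qquad \sum_{j\le i}\hat m_j^2\lesssim\min(1,4^it^2). \tag{2.2}$$
Moreover $|\hat m_j|\asymp2^jt$ when $2^jt$ is bounded, so the second inequality is two-sided for $t\le q$.

The Bessel bound $|J_0(r)|\lesssim(1+r)^{-1/2}$ gives
$$|K_j(x)|\lesssim2^{-j}(1+|x|)^{-1/2}\mathbf 1_{|x|\le2^{j+1}}.$$
Hence $\sum_j2^{-aj}|K_j(x)|\lesssim(1+|x|)^{-3/2-a}$, which is integrable. The same bound follows for $\phi_1$ and its derivatives. The hard core makes the total potential stable.

Call a sequence $c=(c_j)$ *admissible* if $\frac\alpha22^{-aj}\le c_j\le\alpha2^{-aj}$. Put $K=\sum_jc_jK_j$ and, for finite $X$,
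$$H_c(X)=U(X)-\kappa|X|+(f,Kf),\qquad U(X)=3|X|+\sum_{\{x,y\}\subset X}\phi_0(|x-y|).$$
The Hamiltonian of the theorem, including the chemical potential, is $H_c$ for $c=c^\infty:=(\alpha2^{-aj})_j$. Sections 3–5 hold uniformly over admissible $c$.

### Four Fourier estimates

A *bump at $(x,\lambda)$* is a function or vector field $v$ supported in $B(x,\lambda)$ with $|\nabla^lv|\le\lambda^{-l}$ for $l\le4$. For a bump, or a fixed smooth cutoff dilated by $\lambda$,
$$\|[m_j,v]\|_{2\to2}+\|[K_j,v]\|_{2\to2}\lesssim2^j\int|\xi||\hat v(\xi)|\,d\xi\lesssim2^j/\lambda. \tag{2.3}$$

If $v$ is supported in a ball of radius $r$, then $\int_{|p|=s}|\hat v|^2\lesssim r\|v\|^2$ for all $s$. Indeed, cover the circle by four graphs, and use Cauchy–Schwarz in one variable and Plancherel in the other. By (2.2) and duality,
$$\|K_ju\|_{L^2(B(y,r))}\lesssim(r/2^j)^{1/2}\|u\|. \tag{2.4}$$

Fix three smooth radial Fourier multipliers:

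- $\Pi_0$ has symbol $1$ near $0$ and support in $\{|p|<q/2\}$;
- $\Pi_1$ has symbol $1$ on $\{t\le q/10\}$ and support in $\{t\le q/5\}$;
- $\Pi_2$ has symbol $1$ on $\{t\le q/200\}$ and support in $\{t\le q/100\}$.

For $u$ with spectrum in $\{t\le q/100\}$, split $u=u^\flat_\lambda+u^\sharp_\lambda$ according to whether $t\le1/\lambda$ or $t>1/\lambda$. If $t(\xi)\le q/5$, the circles of radius $q$ about $0$ and $\xi$ meet transversally. Their $1/\lambda$-neighbourhoods therefore overlap in area $O(\lambda^{-2})$. Cauchy–Schwarz in the convolution gives
$$\|\Pi_1((u^\flat_\lambda)^2)\|\lesssim\lambda^{-1}\|u\|^2. \tag{2.5}$$

Call a function *negligible* at scale $L$ if it is $O(L^{-1}(1+|x|/L)^{-3})$. Commuting any $\Pi_i$ with a cutoff $\zeta=\zeta_0(\cdot/L)$, acting on a bounded function, produces a negligible error. Set
$$S_i=\sum_{j\le i}(m_jf)^2 .$$
Let $g=f$ or $g=f-f_\Gamma$, and put $u=\Pi_2(\zeta g)$. Then $u-\zeta g$ is negligible. For $\lambda=2^i\le L$, (2.2) and (2.3) give
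$$\|u^\sharp_\lambda\|^2\lesssim\int\zeta^2S_i+(\lambda/L)^2\int_{\operatorname{supp}\zeta+B_\lambda}g^2. \tag{2.6}$$

## 3. Rigidity of density waves

Expanding $f_\Gamma^2$ shows that
$$\Theta=|\Pi_1(f^2)-2f|+|\Pi_0(f^2)-6|$$
vanishes on every lattice. We show that $\Theta$ and $S_i$ control the distance to a single lattice, uniformly in the scale.

**Lemma 1.** *For every $\eta>0$ there is $C_\eta$ such that, if $L=2^\ell\ge C_\eta$ and $\langle S_\ell+\Theta\rangle_{C_\eta L}\le C_\eta^{-3}$, then $\operatorname{dev}(0,L)\le\eta$.*

*Proof.* Otherwise there is a sequence of configurations with $L\to\infty$, $\operatorname{dev}(0,L)>\eta$, and $\int_{B_{CL}}(S_\ell+\Theta)=o(L^2)$ for every fixed $C$. For a fixed profile $\zeta_0$, put $u=\Pi_2(\zeta f)$. By (2.6), for each fixed dyadic $M$,
$$\|u^\sharp_{L/M}\|\lesssim L/M+o(L). \tag{3.1}$$

*A large Fourier coefficient.* Take $\zeta_0\ge0$ nonzero. Since $\Theta$ is small,
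$$\int u^3=2\int\zeta^3f^2+o(L^2)=12\int\zeta^3+o(L^2).$$
We have the identity
$$u^2=(u^\flat)^2+2uu^\sharp-(u^\sharp)^2. \tag{3.2}$$
Apply it with $\lambda=L/M$, using that $u$ is bounded. Then use (2.5) and (3.1) to truncate the third factor. This gives
$$\int u^3=\int u^\flat_{L/M^2}\,(u^\flat_{L/M})^2+O(L^2/M)+o(L^2).$$
Fix $M$ so large that the last integral is $\gtrsim L^2$.

Cut $\{t\le M^2/L\}$ into sectors of angle $1/L$. Three vectors in this annulus that sum to zero form an almost equilateral triangle. So each sector occurs in only $O_M(1)$ contributing triples, and the integral is at most
$$C_ML^{-2}\|u\|^2\sup_{t\le M^2/L}|\hat u|.$$
Hence $|\hat u|\ge c_ML^2$ at some point within $M^2/L$ of a vector $p_1$ of length $q$.

Let $p_2,p_3$ be the rotations of $p_1$ through $\pm2\pi/3$. Along a subsequence, $p_i/q\to n_i$ and
$$f(Lx)e^{-iLp_i\cdot x}\rightharpoonup A_i(x)\quad\text{weak-}*\text{ in }L^\infty,\qquad A_1\ne0 .$$

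*Equations for the limits.* Test $m_\ell f$ against $v(x/L)e^{-ip_i\cdot x}$ with $v\in C_c^\infty$, and move $m_\ell$ onto the test function. After rescaling, the resulting functions are supported in a fixed ball. They converge in $L^2$, because $\hat m_\ell(p_i+\xi/L)\to2q(n_i\cdot\xi)\psi(n_i\cdot\xi)$ boundedly. Thus $(n_i\cdot\xi)\psi(n_i\cdot\xi)\hat A_i=0$. Since $\psi>0$, we get $n_i\cdot\nabla A_i=0$.

Now let $\zeta_0$ be arbitrary. Smallness of $\Theta$ gives
$$L^{-2}\int u^2e^{ip_1\cdot x}\to2\int\zeta_0^2\bar A_1.$$
Write the left side as a convolution of $\hat u$ with itself at $-p_1=p_2+p_3$. At frequencies farther than $CM/L$ from both $p_2$ and $p_3$, one factor belongs to $u^\sharp_{L/M}$. By (3.1), these frequencies contribute $O(1/M)+o(1)$. On the remaining frequencies, the rescaled transforms converge uniformly to those of $\zeta_0A_2$ and $\zeta_0A_3$. Letting $M\to\infty$ identifies the limit as $2\int\zeta_0^2A_2A_3$. Therefore $\bar A_1=A_2A_3$, and likewise for cyclic permutations.

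*Solving the equations.* We have $|A_i|^2=A_1A_2A_3$, so the three moduli agree, and then they take values in $\{0,1\}$. The common modulus is invariant in two directions and is not zero, so it equals $1$.

Write $A_i(x)=b_i(n_i^\perp\cdot x)$. Then $b_1(s)b_2(s')b_3(-s-s')=1$ almost everywhere. The measurable unimodular solutions of this Cauchy–Pexider equation are $b_i(s)=z_ie^{i\tau s}$ with $z_1z_2z_3=1$.

Let $\Gamma$ have the phases $z_i$, and the wave vectors $p_i$ rotated through $\tau/(qL)$. Then $\langle f^2\rangle_L$, $\langle ff_\Gamma\rangle_L$ and $\langle f_\Gamma^2\rangle_L$ all tend to $6$. So $\operatorname{dev}(0,L)\to0$, a contradiction. ∎

For the rest of this section and in Section 4, fix $\Gamma$ and $L$. Choose $\zeta$ equal to $1$ on $B_{5L}$ and supported in $B_{6L}$, with $\sqrt\zeta$ smooth. Put
$$g=f-f_\Gamma,\qquad\delta=\langle g^2\rangle_{16L},\qquad u=\Pi_2(\zeta g),\qquad u_1=\Pi_2(\sqrt\zeta\,g).$$

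**Lemma 2.** *We have $u=Z\cdot\nabla f_\Gamma+w$, where $Z$ is a real vector field with spectrum in $\{|\xi|\le q/10\}$, $\|Z\|^2\lesssim L^2\delta$, and*
$$\|w\|^2\lesssim\|\Pi_1(u_1^2)\|^2+L^2\langle\Theta\rangle_{16L}+1 .$$

*Proof.* Let $V=u-\Pi_1(f_\Gamma u)$. Expanding $f^2$ shows that, up to a negligible term,
$$2V=\Pi_1(u_1^2)-\zeta\,(\Pi_1(f^2)-2f).$$
It therefore suffices to arrange $\|w\|\lesssim\|V\|$.

Take a smooth radial $\vartheta$ equal to $1$ on $B_{q/20}$ and supported in $B_{q/10}$. Define $\hat A_G(\xi)=\vartheta(\xi)\hat u(G+\xi)$, so that $A_{-G}=\bar A_G$.

If $t(p)\le q/100$ and $t(p-G)\le q/100$ for some $G\in\mathcal G$, then $p$ is within $q/20$ of $\mathcal G$. So $\hat u=\hat V$ on the spectrum of $u-\sum_GA_Ge^{iG\cdot x}$, and this difference has norm $O(\|V\|)$.

Localizing $\hat V$ near $G_1$ gives
$$\|A_{G_1}-\bar A_{G_2}-\bar A_{G_3}\|\lesssim\|V\|,$$
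and likewise for cyclic permutations. The system for the real parts has eigenvalues $-1,2,2$, so $\|\operatorname{Re}A_G\|\lesssim\|V\|$. The imaginary parts $y_i=\operatorname{Im}A_{G_i}$ satisfy $\|y_1+y_2+y_3\|\lesssim\|V\|$. Define $Z$ by $G_i\cdot Z=y_i-\frac13(y_1+y_2+y_3)$. ∎

We will use the following bound, valid for every real vector field $z\in L^2$ and $r\le L$:
$$\langle\operatorname{dev}(\cdot,r)\rangle_L\lesssim\langle|g-z\cdot\nabla f_\Gamma|^2\rangle_{2L}+L^{-2}\sup_{|y|\le2r}\|z(\cdot+y)-z\|^2+\frac{\|z\|^4}{L^2r^2}. \tag{3.3}$$
To prove it, let $\bar z$ be the mean of $z$ on $B(x,r)$. Compare $f$ on that ball with
$$f_\Gamma(\cdot+\bar z)=f_\Gamma+\bar z\cdot\nabla f_\Gamma+O(|\bar z|^2).$$
Then average over $x$ and use $|\bar z|\lesssim\|z\|/r$.

**Lemma 3.** *If $\lambda=2^i=L/M\le L$, then*
$$\langle g^4\rangle_L+\langle\operatorname{dev}(\cdot,L/M^2)\rangle_L\lesssim\langle S_i+\Theta\rangle_{16L}+L^{-1}+M^{-2}\delta+M^4\delta^2 .$$

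*Proof.* Denote the right side by $\Delta$. By (2.6), the $\sharp$ parts of $u$ and $u_1$ have squared norm $O(L^2\Delta)$.

The function $\Pi_1(u_1^2)$ is bounded. Estimate the first two terms of (3.2) in $L^2$ and the third in $L^1$. With (2.5), this gives
$$\|\Pi_1(u_1^2)\|^2\lesssim\lambda^{-2}\|u_1\|^4+\|(u_1)^\sharp_\lambda\|^2 .$$
Thus $\|w\|^2\lesssim L^2\Delta$.

The next observation is a form of Korn's inequality. For every $\xi$, at least two indices satisfy $|G_i\cdot\xi|\ge q|\xi|/2$. Also $|G+\xi|^2-|{-G}+\xi|^2=4G\cdot\xi$. Hence
$$\text{for }|\xi|\le3,\text{ two non-parallel }G\in\mathcal G\text{ satisfy }t(G+\xi)\asymp|\xi|. \tag{3.4}$$
For these $\xi$ we also have
$$\hat u(G+\xi)=iG\cdot\hat Z(\xi)+\hat w(G+\xi). \tag{3.5}$$

Let $z$ be the part of $Z$ with $|\xi|\le C/\lambda$, where $C$ is large. By (3.4) and (3.5),
$$\|Z-z\|^2\lesssim\|u^\sharp_\lambda\|^2+\|w\|^2\lesssim L^2\Delta .$$
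Moreover $\|\nabla z\|\lesssim\|z\|/\lambda$ and $\int|z|^4\lesssim\lambda^{-2}\|z\|^4$. Now apply (3.3), and use the pointwise bound $g^4\lesssim|z|^4+|g-z\cdot\nabla f_\Gamma|^2$. ∎

## 4. Regularity from force balance

Up to a constant factor, the long-range force density is $F=(Kf)\nabla f$. Define
$$\mathcal M_\lambda\Phi(x)=\sup\Big\{\lambda^{-2}\Big|\int v\cdot\Phi\Big|:\ v\text{ a bump at }(x,\lambda)\Big\},\qquad R=\Theta+\sum_\lambda\lambda^a\mathcal M_\lambda F .$$
We show in Section 5 that $R$ has small expectation.

At scale $L=2^\ell$, split $K=K_\le+K_>$ according to whether $j\le\ell$ or $j>\ell$. With $\gamma=a-\frac12>0$, put
$$Y_L=L^{2a}\langle(K_>f)^2\rangle_{16L},\qquad T_L(\Gamma)=\sup_{r\ge L}(L/r)^\gamma\langle g^2\rangle_r,\qquad T_L=\min_\Gamma T_L(\Gamma).$$
For $B(y,r)\subset B_{16L}$, estimate (2.4) and the finite range of $K_j$ give
$$\|K_>f\|_{L^2(B(y,r))}\lesssim\sum_{j>\ell}2^{-aj}(r2^j)^{1/2}(2^j/L)^{\gamma/2}\,T_L(\Gamma)^{1/2}\lesssim r^{1/2}L^{-\gamma}T_L(\Gamma)^{1/2}. \tag{4.1}$$
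In particular, $\delta+Y_L\lesssim T_L(\Gamma)\lesssim1$.

**Lemma 4.** *There is a real vector field $z$ such that:*

(i) $\langle|g-z\cdot\nabla f_\Gamma|^2\rangle_{2L}\lesssim\delta^{2/3}\langle g^4\rangle_{16L}^{1/3}+\langle R\rangle_{16L}+L^{a-1}$;

(ii) $\|z\|^2\lesssim L^2(\delta+Y_L)$ *and* $\|z(\cdot+y)-z\|^2\lesssim(|y|/L)^{2a}L^2(\delta+Y_L)$;

(iii) $|z(0)|^2\lesssim T_L(\Gamma)$ *and* $|z(x)-z(0)|^2\lesssim(|x|/L)^{2\gamma}T_L(\Gamma)$ *for* $x\in B_{2L}$.

*Proof.* **The equation.** Since $K_\le f_\Gamma=0$, we have $(K_\le u)\nabla f_\Gamma=\Phi_1+\Phi_2+\Phi_3$, where
$$\Phi_1=([K_\le,\zeta]g)\nabla f_\Gamma-\zeta(K_>f)\nabla f,\qquad\Phi_2=-\zeta(K_\le g)\nabla g,\qquad\|\Phi_3-\zeta F\|_1\lesssim L .$$
By (2.2), $\hat K_\le\lesssim t^a$. So (3.5) shows that, for $|\xi|\le3$, the Fourier transform of $(K_\le u)\nabla f_\Gamma$ is
$$\mathcal L(\xi)\hat Z(\xi)+O\Big(|\xi|^a\sum_G|\hat w(G+\xi)|\Big),\qquad\mathcal L(\xi)=\sum_G\hat K_\le(G+\xi)\,G\otimes G .$$

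**The inverse.** Let $\lambda\le L$ and $\frac13\le|\xi|\le3$. By (3.4), the term with $2^j=\lambda$ gives $\lambda^a\mathcal L(\xi/\lambda)\gtrsim I$.

Fix $1<\sigma<a+\frac12$. We claim that $\lambda^a\mathcal L(\cdot/\lambda)$ is bounded in $H^\sigma$ on this annulus. Put $N=2^j/\lambda$. If $N\le1$, the $j$th term has $C^2$ norm $O(N^{2-a})$.

If $N>1$, its derivatives of order $l$ are $O\big(N^{l-a}(1+N\lambda\,t(G+\xi/\lambda))^{-10}\big)$. The set where $\lambda\,t(G+\xi/\lambda)\le s$ has area $O(s)$. By interpolation, the $H^\sigma$ norm of the term is $O(N^{\sigma-a-1/2})$. Both bounds are summable over $j$, which proves the claim. Since $\sigma>1$, the inverse matrix is also bounded in $H^\sigma$.

Choose a smooth radial dyadic partition $h_*(L\xi)+\sum_{\lambda\le L}h(\lambda\xi)=1$ on $\{|\xi|\le1\}$, with $h$ supported in $\{\frac12\le|\xi|\le2\}$. Let $J_\lambda$ have symbol $h(\lambda\xi)\mathcal L(\xi)^{-1}$, and put $J=\sum_{\lambda\le L}J_\lambda$. The kernel of $J_\lambda$ is $\lambda^{a-2}k_\lambda(x/\lambda)$, where
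$$\int(1+|x|)^{2\sigma}\big(|k_\lambda|^2+|\nabla k_\lambda|^2\big)\lesssim1. \tag{4.2}$$
In particular, its $L^1$ norm is $O(\lambda^a)$. With $D=-i\nabla$, we obtain
$$Z=z+J\Phi_2+J\Phi_3+w',\qquad z:=h_*(LD)Z+J\Phi_1,\qquad\|w'\|\lesssim\|w\| .$$

**Bounds on $z$.** By (2.3) and $a<1$, we have $\|[K_\le,\zeta]g\|\lesssim L^{1-a}\delta^{1/2}$. Therefore
$$\|J_\lambda\Phi_1\|\lesssim(\lambda/L)^aL(\delta+Y_L)^{1/2}.$$
Summing over $\lambda$, with the extra factor $\min(1,|y|/\lambda)$ for differences, gives (ii).

On $B_{2L}$ we also have
$$|J_\lambda\Phi_1|+\lambda|\nabla J_\lambda\Phi_1|\lesssim(\lambda/L)^\gamma T_L(\Gamma)^{1/2}.$$
For the $K_>$ term, apply (4.1) with $r=\lambda$. This suffices because, by (4.2), the $L^2$ norms of $k_\lambda$ and $\nabla k_\lambda$ on unit squares are summable. The commutator term vanishes on $B_{3L}$, so (4.2) and Cauchy–Schwarz bound its contribution by $C\lambda^{a-1}(\lambda/L)L^{1-a}\delta^{1/2}$.

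Summing over $\lambda$ gives (iii). In both (ii) and (iii), the term $h_*(LD)Z$ is handled by Bernstein's inequality.

**The force term.** Decomposing a Schwartz kernel into bumps gives
$$|h(\lambda D)(\zeta\Phi)|(x)\lesssim\int_{B_{7L}}\lambda^{-2}(1+|x-y|/\lambda)^{-3}\mathcal M_\lambda\Phi(y)\,dy. \tag{4.3}$$
The same holds with $h$ replaced by a cutoff equal to $1$ on its support. Hence
$$\|J\Phi_3\|_1\lesssim L^2\big(\langle R\rangle_{16L}+L^{a-1}\big).$$

**The quadratic term.** Let $[\,\cdot\,]_\lambda(x)$ be the root mean square over $B(x,3\lambda)$, and put $g_*=|g|+|\nabla g|$. Then
$$\mathcal M_\lambda\big((K_jg)\nabla g\big)\lesssim\min(1,2^j/\lambda)\,[g_*]_\lambda\big([m_jg]_\lambda+[K_jg]_\lambda\big).$$
For $2^j\ge\lambda$ this is Cauchy–Schwarz. For $2^j<\lambda$ it follows from (2.3) and the identity
$$(v\cdot\nabla g,K_jg)=([m_j,v]\cdot\nabla g,\,m_jg)-\tfrac12\int(\operatorname{div}v)(m_jg)^2 .$$

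The weights $(\lambda/2^j)^a\min(1,2^j/\lambda)$ decay geometrically away from $2^j=\lambda$. Also
$$\sum_{j\le\ell}\int_{B_{10L}}\big((m_jg)^2+(K_jg)^2\big)\lesssim L^2\delta .$$
So on $B_{7L}$, the $\ell^2$ norm over $\lambda\le L$ of $\lambda^a\mathcal M_\lambda((K_\le g)\nabla g)$ is at most $\sup_{\lambda\le L}[g_*]_\lambda$ times a function of $L^2$ norm $O(L\delta^{1/2})$. By the maximal theorem and $g=\Pi_2g$, this supremum has $L^4(B_{7L})$ norm $O(\|g\|_{L^4(B_{16L})}+L^{-3})$.

The $H^\sigma$ bound above is the hypothesis of Hörmander's multiplier theorem. Together with the Littlewood–Paley inequality, it gives
$$\|J\Phi_2\|_{4/3}\lesssim\Big\|\Big(\sum_{\lambda\le L}|\lambda^ah(\lambda D)\Phi_2|^2\Big)^{1/2}\Big\|_{4/3}.$$
Now use (4.3), the Fefferman–Stein vector-valued maximal inequality, and Hölder's inequality. (See [23] for these standard theorems.) The result is
$$\int|J\Phi_2|^{4/3}\lesssim L^2\delta^{2/3}\langle g^4\rangle_{16L}^{1/3}+1 .$$

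**Conclusion.** By (iii), $g-z\cdot\nabla f_\Gamma$ is bounded on $B_{2L}$. There its square is therefore
$$\lesssim|w|^2+|w'|^2+|J\Phi_2|^{4/3}+|J\Phi_3|+L^{-2}.$$
Lemma 2 gives $\|w\|^2\lesssim L^2\langle g^4+\Theta\rangle_{16L}+1$. Since $\langle g^4\rangle_{16L}\lesssim\delta$, (i) follows. ∎

## 5. Estimates for Gibbs states

We use the following standard facts about hard-core pair potentials with integrable tails [17, 24]. Let $d\omega=\sum_Ndx_1\cdots dx_N/N!$.

- The pressure $P(c)=\lim(\beta|\Lambda|)^{-1}\log\int_{\omega\subset\Lambda}e^{-\beta H_c}d\omega$ exists along squares.
- For a stationary law $\nu$, let $I_\Lambda$ be the relative entropy of its marginal on $\Lambda$ with respect to $d\omega$. The density $I=\lim I_\Lambda/|\Lambda|$ exists, and $-|\Lambda|\le I_\Lambda\le I|\Lambda|$ for squares.
- Stationary Gibbs states exist. Their ergodic components are Gibbs states, and so are their conditional laws given tail variables.

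Let $\rho$ and $\bar U$ be the mean densities of $|X|$ and $U$ under $\nu$, and put $\sigma_j=\mathbb E(m_jf(0))^2$. The variational principle states that
$$P(c)\ge\kappa\rho-\bar U-\sum_jc_j\sigma_j-I/\beta,\quad\text{with equality if $\nu$ is Gibbs for }H_c. \tag{5.1}$$

In this section, $\nu$ is a stationary Gibbs state for an admissible $c$, with $\kappa$ small and $\beta\ge\kappa^{-3}$. Put
$$s_j=\mathbb ES_j(0),\qquad d_j=\mathbb E\operatorname{dev}(0,2^j),\qquad E_j=\sum_{i\ge j}2^{-ai}s_i,\qquad\operatorname{err}_j=\mathbb ER(0)+2^{-(1-a)j}.$$
Integrating (2.2) against the spectral measure of $f$ gives $s_j\le s_{j+1}\lesssim s_j\lesssim1$.

**Lemma 5.** $\mathbb E\mathcal M_\lambda F(0)\lesssim1/\lambda$.

*Proof.* The energy of inserting a particle is at least any one of its $\phi_0$-interactions minus a constant. By the DLR equations, the mean density of $\sum_{\text{pairs}}|\phi_0'|$ is therefore at most
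$$C+C\int_{\phi_0>C}|\phi_0'|\,e^{-(\phi_0-C)}\,dr\lesssim1 .$$

Let $v$ be a smooth vector field supported in $B_{2\lambda}$, with $|v|\le1$ and $|\nabla v|\le A/\lambda$, where $A\ge1$. Put $\partial_v=\sum_{x\in X}v(x)\cdot\nabla_x$ and $W=\int v\cdot F$. The first paragraph gives $\mathbb E|\partial_vU|\lesssim A\lambda$. Also $\|\partial_vf+v\cdot\nabla f\|_1\lesssim A\lambda$, and $Kf$ is bounded. Hence
$$\partial_vH_c=\partial_vU-2W+O(A\lambda).$$
Since $\partial_vf$ and its gradient are bounded, $|\partial_vW|\lesssim\lambda^2$.

The Boltzmann factor is smooth. Integration by parts in the DLR equations, with $\Psi=\tanh(W/\lambda)$, gives
$$\beta\,\mathbb E[\Psi\,\partial_vH_c]=\mathbb E\Big[\partial_v\Psi+\Psi\sum_{x\in X}\operatorname{div}v(x)\Big]=O(A\lambda).$$
As $W\Psi\ge|W|-\lambda$ and $\beta\ge1$, we get $\mathbb E|W|\lesssim A\lambda$.

Every bump at $(0,\lambda)$ is a fixed cutoff times a series $\sum_{n\in\mathbb Z^2}v_ne^{in\cdot x/\lambda}$ with $|v_n|\lesssim(1+|n|)^{-4}$. Apply the bound to each mode, with $A\lesssim1+|n|$, and sum. ∎

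**Lemma 6.** *As $\kappa\to0$, we have $\rho\to\rho_0$, $\mathbb ER(0)\to0$, and $s_j,d_j\to0$ for each fixed $j$. The convergence is uniform in $\beta\ge\kappa^{-3}$, $c$ and $\nu$.*

*Proof.* Call two particles neighbours if their distance is below $1.1$. By the cosine rule, two neighbours of a particle subtend an angle greater than $53^\circ$, so there are at most six. Hence
$$U_x:=3+\tfrac12\sum_{y\ne x}\phi_0(|x-y|)\ge0,$$
with equality exactly when $x$ has six neighbours at distance $1$.

In that case, the hard core forces consecutive neighbours to subtend an angle below $64^\circ$, so they are neighbours of each other. A nonempty configuration with all $U_x=0$ therefore contains a lattice. By the hard core, it equals that lattice.

Placing one particle within $\beta^{-1/2}$ of each lattice site gives
$$P(c)\ge\kappa\rho_0-C\beta^{-1}\log\beta\ge\kappa\rho_0-C\kappa^2 .$$
By (5.1), $\bar U+\kappa(\rho_0-\rho)\lesssim\kappa^2$. Thus $\bar U\to0$ and $\liminf\rho\ge\rho_0$.

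The configuration space is compact and $\bar U$ is lower semicontinuous. So every weak limit of the states is supported on lattices and the empty configuration. The density bound excludes the latter.

It follows that $\rho\to\rho_0$, and that $s_j$, $d_j$, $\mathbb E\Theta(0)$ and $\mathbb E|F(0)|$ tend to zero. Finally, by Lemma 5,
$$\sum_\lambda\lambda^a\,\mathbb E\mathcal M_\lambda F(0)\lesssim\sum_\lambda\lambda^a\min\big(\lambda^{-1},\mathbb E|F(0)|\big)\to0. \qquad∎$$

This proof and (5.1) also show that $P(c)$, $\bar U$ and $I/\beta$ are bounded.

### Cutting and pasting

Let $Q$ be a square of large side $L=2^\ell$, and let $Q^\circ$ be the concentric square of side $L-4$. For $\omega\subset Q$ and a lattice $\Gamma$, define
$$g^\omega=\chi*(\omega-\Gamma\cap Q),\qquad H^c_{Q,\Gamma}(\omega)=U(\omega)-\kappa|\omega|+(g^\omega,Kg^\omega).$$
Boundary interactions will be controlled by
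$$W_Q(u)=\sum_{j\le\ell}2^{-aj}\int_{\operatorname{dist}(x,\partial Q)\le2^{j+1}}u^2 .$$
We use three facts.

**(a)** Restricting a configuration to $Q$, instead of restricting its smoothed field, makes a bounded error of $L^1$ norm $O(L)$. Because $K\in L^1$, this changes long-range energies by $O(L)$. It also changes $W_Q$ by $O(L)$.

**(b)** The operator $K_j$ is bounded on $L^2$ and has range $2^{j+1}$. So the $K_\le$-interaction across $\partial Q$ is bounded by $CW_Q$ of the fields on the two sides. Also $\|K_>\|_{2\to2}\lesssim L^{-a}$ and $L^{-a}\|u\mathbf 1_Q\|^2\le W_Q(u)$.

**(c)** The average of $W_Q(u)$ over translates with centre in $B_{L/8}$ is $O(L^{2-a}\langle u^2\rangle_{4L})$, because $a<1$. This remains true if the centres are restricted to a lattice.

Fix a set $\mathcal N$ of at most $L^C$ lattices whose fields approximate every $f_\Gamma$ to within $1/L$ on $B_{4L}$.

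**Lemma 7.** *Let $A$ be a sufficiently large constant. For all $Q$ and $\Gamma$,*
$$\frac1\beta\log\int_{\omega\subset Q}e^{-\beta[H^c_{Q,\Gamma}+AW_Q(g^\omega)]}d\omega\le P(c)L^2+CL. \tag{5.2}$$
*For some pair $(Q,\Gamma)$, and hence for all its rigid images,*
$$\frac1\beta\log\int_{\omega\subset Q^\circ}e^{-\beta[H^c_{Q,\Gamma}+AW_Q(g^\omega)]}d\omega\ge\Big(P(c)+\sum_{j>\ell}c_j\sigma_j\Big)L^2-C_A(L^{2-a}d_{\ell+2}+L). \tag{5.3}$$

*Proof.* For (5.2), use the axes of $Q$. For each $n\in\mathbb Z^2$, translate $Q$ by a period of $\Gamma$ within distance $1$ of $(L+4)n$. The resulting squares $Q_n$ are at distance at least $2$ from each other.

Put configurations $\omega_n$ in those $Q_n$ that lie in a large square $\Lambda$. The total field is
$$f_\Gamma\mathbf 1_\Lambda+\sum_ng^{\omega_n}\mathbf 1_{Q_n},$$
up to a bounded error of $L^1$ norm $O(L)$ per square plus $o(|\Lambda|)$. Since $Kf_\Gamma=0$, we have $\|K(f_\Gamma\mathbf 1_\Lambda)\|_1=o(|\Lambda|)$. By (a) and (b),
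$$H_c\Big(\bigcup_n\omega_n\Big)\le\sum_n\big[H^c_{Q_n,\Gamma}(\omega_n)+AW_{Q_n}(g^{\omega_n})+CL\big]+o(|\Lambda|).$$
Integrate over the $\omega_n$ and let $\Lambda$ grow. This proves (5.2).

For (5.3), centre $Q$ at $0$ and sample $X$ from $\nu$. Let $\hat\Gamma\in\mathcal N$ minimize $W_Q(f-f_\Gamma)$. By stationarity and (c), the expected minimum is $O(L^{2-a}d_{\ell+2}+L)$. For $\omega=X\cap Q^\circ$, (a) and (b) give
$$\mathbb E\big[H^c_{Q,\hat\Gamma}+AW_Q(g^\omega)\big]\le\Big(\bar U-\kappa\rho+\sum_{j\le\ell}c_j\sigma_j\Big)L^2+C_A(L^{2-a}d_{\ell+2}+L).$$

The law of $(\omega,\hat\Gamma)$ has relative entropy at most $I|Q^\circ|$ with respect to $d\omega$ times counting measure. Jensen's inequality and equality in (5.1) therefore give (5.3) for the sum of the integrals over $\Gamma\in\mathcal N$. Keeping only the largest term costs $O(\log L)$. ∎

**Lemma 8.** *There is $\theta<1$ such that, for all $j$,*
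$$d_j\lesssim s_j+\operatorname{err}_j,\qquad E_j\lesssim2^{-aj}(s_j+\operatorname{err}_j),\qquad E_{j+1}\le\theta E_j+2^{-aj}\operatorname{err}_j .$$

*Proof.* Apply Lemma 3 with $L=M^22^j$ and with the lattice that minimizes $\delta$. If $\delta\le M^{-6}$, then $M^4\delta^2\le M^{-2}\delta$. By Lemma 1 and Markov's inequality,
$$\Pr(\delta>M^{-6})\le C_M(s_j+\operatorname{err}_j).$$
Writing $2^m=16M^2$, we get
$$d_j\le CM^{-2}d_{j+m}+C_M(s_j+\operatorname{err}_j).$$
Since $a<1$, we can fix $M$ with $CM^{-2}\le\frac122^{-am}$. Iterating,
$$2^{-aj}d_j\lesssim\sum_{l\ge0}2^{-l}\,2^{-a(j+lm)}(s_{j+lm}+\operatorname{err}_j).$$
Use $s_{i+1}\lesssim s_i$ on the first $N$ terms. For every $N$, this yields
$$2^{-aj}d_j\le C2^{-N}E_j+C_N2^{-aj}(s_j+\operatorname{err}_j). \tag{5.4}$$

On the other hand, $E_j\asymp2^{-aj}s_j+\sum_{i>j}2^{-ai}\sigma_i$. Comparing (5.2) with (5.3) gives
$$E_j\lesssim2^{-aj}(s_j+d_{j+2})+2^{-j}.$$
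(For bounded $j$ this is trivial.) Insert (5.4) at index $j+2$ with $N$ large, and absorb the term containing $E_{j+2}\le E_j$. This proves the second assertion. The first then follows from (5.4), and the third from $E_{j+1}=E_j-2^{-aj}s_j$. ∎

**Lemma 9.** *Let $c'\le c$ be admissible and let $L=2^\ell$ be large. With $\nu$-probability at least $1-L^Ce^{-L}$,*
$$\sum_{j\le\ell-3}(c_j-c'_j)\langle(m_jf)^2\rangle_{L/8}\lesssim P(c')-P(c)+L^{-a}\big(\operatorname{dev}(0,4L)+Y_L+d_{\ell+2}\big)+L^{-1}.$$

*Proof.* For each $\Gamma\in\mathcal N$, choose a square $Q$ such that $(Q,\Gamma)$ satisfies (5.3). Consider its translates by periods of $\Gamma$ that have centre in $B_{L/8}$. This gives at most $L^C$ pairs. Fix one, and put
$$\omega=X\cap Q,\qquad g=f-f_\Gamma,\qquad g'=g-g^\omega,\qquad V=W_Q(g')+L^a\|\mathbf 1_QK_>g'\|^2 .$$
Both $g'$ and $V$ depend only on $X\setminus Q$.

Because $Kf_\Gamma=0$, the conditional Hamiltonian in $Q$ is, up to a constant,
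$$H^c_{Q,\Gamma}(\omega)+2(g^\omega,Kg')+(\phi_0\text{-interaction across }\partial Q).$$
The last term is at least $-CL$, and it vanishes if $\omega\subset Q^\circ$. By (a) and (b), the middle term is $O(W_Q(g^\omega)+V+L)$.

Let $\Psi=\sum_j(c_j-c_j')\|m_jg^\omega\|^2$. In the conditional expectation below, bound the numerator by (5.2) for $c'$ and the denominator by (5.3) for $c$. For a large constant $A'$,
$$\frac1\beta\log\mathbb E\big[e^{\beta(\Psi-A'W_Q(g^\omega))}\,\big|\,X\setminus Q\big]\le(P(c')-P(c))L^2+C(V+L^{2-a}d_{\ell+2}+L).$$
Also $W_Q(g^\omega)+V\lesssim W_Q(g)+L^{2-a}Y_L+L$. By Markov's inequality, outside an event of probability $e^{-L}$,
$$\Psi\lesssim(P(c')-P(c))L^2+W_Q(g)+L^{2-a}(Y_L+d_{\ell+2})+L .$$

Take a union bound over the pairs. Choose $\Gamma\in\mathcal N$ nearly optimal on $B_{4L}$, and choose $Q$ by (c). Finally, $g^\omega=g+O(L^{-1})$ on $B_{4^{-1}L}$. So $\Psi+L$ dominates, up to a constant, $L^2$ times the left side of the assertion. ∎

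## 6. Induction over scales

Weaken the interaction by setting
$$c^k_j=\alpha\big(2^{-aj}-\tfrac122^{-a\max(j,k)}\big).$$
These sequences are admissible, and they increase to $c^\infty$ as $k\to\infty$.

**Proposition 10.** *For every sufficiently small $\varepsilon>0$ there is $\kappa_0>0$ such that, for $0<\kappa\le\kappa_0$, $\beta\ge\kappa^{-3}$ and all $k\ge0$,*
$$P(c^k)-P(c^\infty)\le\varepsilon2^{-ak}. \tag{$I_k$}$$

*Proof.* Apply (5.1) to a stationary Gibbs state for $c^k$. The left side of $(I_k)$ is then $O(E_k)$ in that state. By Lemma 6, $(I_k)$ holds for any fixed finite range of $k$ once $\kappa$ is small. It remains to prove the induction step for large $k$ and small $\kappa$.

We choose a large integer $n$, then a small $\eta$, then a small $\varepsilon$. With these fixed, $o(1)$ denotes a quantity that tends to zero uniformly as $\min(k,1/\kappa)\to\infty$. Constants without subscripts do not depend on $n,\eta,\varepsilon$.

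Assume $(I_i)$ for all $i\le k$, and let $\nu$ be a stationary Gibbs state for $c^{k+1}$. For $j\le i\le k$,
$$c^{k+1}_j-c^i_j\gtrsim2^{-ai},\qquad P(c^i)-P(c^{k+1})\le\varepsilon2^{-ai}.$$
So (5.1) gives
$$s_k\lesssim\varepsilon. \tag{6.1}$$
Our goal is to improve (6.1) by a small constant factor.

Lemma 9 with $c'=c^i$ gives, for $r=2^\ell$ and all $i\le\min(k,\ell-3)$,
$$\langle S_i\rangle_{r/8}\lesssim\varepsilon+(2^i/r)^a\big(\operatorname{dev}(0,4r)+Y_r+d_{\ell+2}+r^{a-1}\big), \tag{6.2}$$
outside an event of probability $r^Ce^{-r}$.

Since $f$ is bounded, only radii up to $C_\eta r$ can make $T_r(\Gamma)$ exceed $\eta$. Hence, for a suitable power of two $C_\eta$,
$$\Pr(T_r>\eta)\le C_\eta^3\,\mathbb E\operatorname{dev}(0,C_\eta r). \tag{6.3}$$

Put $L=2^{k+n}$.

**Step 1: order passes to all smaller scales.** We claim that
$$\Pr\big(T_L\le\eta,\ \text{but }\operatorname{dev}(0,r)>C\eta\text{ for some }r\in[1,L]\big)=o(1). \tag{6.4}$$
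Fix a large $r_1$ with $r_1^{a-1}\le\varepsilon$. Consider the event on which

- (6.2) holds for all dyadic $r\ge r_1$;
- $\sup_r\langle R\rangle_r\le\varepsilon$;
- $T_r\le\eta$ for all dyadic $r\le r_1$.

Wiener's maximal inequality gives $\Pr(\sup_r\langle R\rangle_r>\varepsilon)\lesssim\mathbb ER(0)/\varepsilon$. With (6.3) and Lemma 6, the complement of our event has probability at most $\sum_{r\ge r_1}r^Ce^{-r}+o(1)$. Since $r_1$ is arbitrary, it suffices to show on this event that
$$T_r\le\eta\ \Longrightarrow\ T_{r/M}\le\eta\qquad(r\text{ dyadic},\ r_1\le r\le L)$$
for a fixed power of two $M$.

Suppose $T_r(\Gamma)\le\eta$. Let $M_0$ be another large power of two, and put $2^i=\min(r/M_0,2^k)$. By Lemma 8 and (6.1), $d_j\le C_n\varepsilon\le\eta$ whenever $r_1\le2^j\le2^{13}L$. So (6.2) at scale $2^{11}r$ gives
$$\langle S_i\rangle_{256r}\lesssim\varepsilon+M_0^{-a}\eta .$$
Apply Lemma 3 at scale $16r$. The ratio $16r/2^i$ lies between $M_0$ and $2^{n+4}M_0$. Hence
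$$\langle g^4\rangle_{16r}\lesssim\varepsilon+M_0^{-a}\eta+16^nM_0^4\eta^2\lesssim M_0^{-a}\eta,$$
provided $\eta$ and then $\varepsilon$ are small.

Take $z$ from Lemma 4 at scale $r$, and put $\tilde g=f-f_\Gamma(\cdot+z(0))$. By (i) and (iii), for $r/M\le r'\le r$,
$$\langle\tilde g^2\rangle_{r'}\lesssim(r'/r)^{2\gamma}\eta+\eta^2+M^2(M_0^{-a/3}\eta+\varepsilon).$$
For $r'\ge r$ we have $\langle\tilde g^2\rangle_{r'}\lesssim(r'/r)^\gamma\eta$. Therefore
$$T_{r/M}\le C\big[M^{-\gamma}\eta+\eta^2+M^2(M_0^{-a/3}\eta+\varepsilon)\big].$$
Choose $M$ large and then $M_0$ large, both independently of $n$. For small $\eta$ and then small $\varepsilon$, the right side is at most $\eta$. This proves (6.4).

**Step 2: a gain on the ordered event.** Let $\mathcal F$ be the random set of centres $x$ at which the event in (6.4) occurs. Then $\mathbb E\langle\mathbf 1_{\mathcal F}\rangle_{16L}=o(1)$.

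Let $\mathcal A=\{T_L\le\eta/C_0\}$. Choose the constant $C_0$ so that, on $\mathcal A$, the inequality $T_L\le\eta$ holds at every centre in $B_{16L}$. Put
$$\mathcal D=\operatorname{dev}(0,32L)+Y_L .$$
Work on $\mathcal A$, where $\mathcal D\lesssim\eta$. Let $\Gamma$ be optimal on $B_{32L}$, and put $g=f-f_\Gamma$. We claim that
$$\langle g^4\rangle_{16L}\lesssim\eta^{1/4}\mathcal D+\langle\mathbf 1_{\mathcal F}\rangle_{16L}. \tag{6.5}$$

Put $\tau=\eta^{1/8}$, and suppose $x\in B_{16L}\setminus\mathcal F$ satisfies $|g(x)|>\tau$. Since $g$ is Lipschitz, the mean of $g^2$ on $B(x,r_0)$ exceeds $\tau^4/C_1$ for a constant $C_1$. Let $r(x)\le L$ be the largest dyadic radius for which the mean exceeds $\tau^4/C_1$. Then $r_0\le r(x)\le L/8$, because $\eta\ll\tau^4$.

On $B(x,4r(x))$, the mean of $g^2$ is $O(\tau^4)$. As $x\notin\mathcal F$, some lattice $\Gamma_x$ approximates $f$ there with mean square error $O(\eta)$. By (2.1), $|f_\Gamma-f_{\Gamma_x}|\le C\tau^2\le\tau/2$ on this ball. By Chebyshev's inequality, the part of the ball where $|g|>\tau$ has area $O(\eta\tau^{-2}r(x)^2)$.

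By Vitali's lemma, there are disjoint balls $B(x,r(x))$ whose fourfold enlargements cover all such points $x$. They satisfy $\sum r(x)^2\lesssim\tau^{-4}L^2\mathcal D$. Thus
$$\big|\{|g|>\tau\}\cap B_{16L}\setminus\mathcal F\big|\lesssim\eta\tau^{-6}L^2\mathcal D .$$
Where $|g|\le\tau$, we have $g^4\le\tau^2g^2$. This proves (6.5).

By (2.2) and the finite range of $m_j$, we have $\langle S_k\rangle_{L/8}\lesssim\langle\operatorname{dev}(\cdot,2^{k+1})\rangle_L$. Now combine (3.3), Lemma 4(i)–(ii) and (6.5). On $\mathcal A$,
$$\langle S_k\rangle_{L/8}\lesssim\big(2^{-2an}+4^n\eta+\eta^{1/12}\big)\mathcal D+\langle\mathbf 1_{\mathcal F}\rangle_{16L}^{1/3}+\langle R\rangle_{16L}+L^{a-1}. \tag{6.6}$$
Take $\eta$ so small that the coefficient of $\mathcal D$ is $O(2^{-an})$.

**Step 3: closing the induction.** By (6.3), Lemma 8 and (6.1),
$$\Pr(\mathcal A^c)\le C_{n,\eta}\,\varepsilon+o(1).$$
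Use (6.6) on $\mathcal A$. On $\mathcal A^c$, use (6.2) with $r=L$ and $i=k$, and use $\langle S_k\rangle_{L/8}\lesssim1$ where (6.2) fails. Taking expectations,
$$s_k\le C2^{-an}\big(\mathbb E\mathcal D+d_{k+n+2}\big)+C_{n,\eta}\varepsilon^2+o(1).$$

By Minkowski's inequality and Cauchy–Schwarz,
$$\mathbb EY_L\lesssim L^{2a}\Big(\sum_{j>k+n}2^{-aj}\sigma_j^{1/2}\Big)^2\lesssim L^aE_{k+n}.$$
Lemma 8 and (6.1) now give
$$\mathbb E\mathcal D+d_{k+n+2}\lesssim L^aE_{k+n}+o(1)\lesssim2^{an}\theta^n\varepsilon+o(1).$$
Finally, by (5.1) and Lemma 8,
$$P(c^{k+1})-P(c^\infty)\lesssim E_k\lesssim2^{-ak}\big(\theta^n\varepsilon+C_{n,\eta}\varepsilon^2+o(1)\big).$$

The implied constant does not depend on $n$, $\eta$ or $\varepsilon$. Choose $n$ large, then $\eta$ as required above, then $\varepsilon$ small. For large $k$ and small $\kappa$, the last bound gives $(I_{k+1})$. ∎

## 7. Proof of the theorem

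Let $\nu$ be an ergodic stationary Gibbs state for $c^\infty$. By (5.1) and Proposition 10,
$$\tfrac\alpha22^{-ak}s_k\le P(c^k)-P(c^\infty)\le\varepsilon2^{-ak}\qquad\text{for all }k .$$
For small $\kappa$, Lemmas 6 and 8 then give $d_k\lesssim\varepsilon$ for all large $k$.

**Bragg peaks.** Let $\mathcal C(y)=\mathbb Ef(0)f(y)$, and fix $r$. By the ergodic theorem and equicontinuity, almost surely
$$\langle f\,f(\cdot+y)\rangle_{L/2}\to\mathcal C(y)\quad\text{uniformly for }|y|\le r .$$
For every large dyadic $L$, we have $\operatorname{dev}(0,L)\lesssim\varepsilon$ with probability at least $\frac12$. So some hexagon $\mathcal G$ of wave vectors satisfies
$$\Big|\mathcal C(y)-\sum_{G\in\mathcal G}e^{iG\cdot y}\Big|\lesssim\sqrt\varepsilon\qquad(|y|\le r).$$
The set of orientations is compact, so one hexagon works for all $y$.

Average against $e^{-iG\cdot y}$ over large balls. This shows that the spectral measure of $f$ has an atom of mass at least $1-C\sqrt\varepsilon$ at each $G\in\mathcal G$. Its total mass is $\mathcal C(0)\le6+C\sqrt\varepsilon$. For small $\varepsilon$, any rotation that preserves $\nu$ must therefore preserve $\mathcal G$.

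**Periodic states.** Let $\Gamma\ni0$ be the lattice with wave vectors $\mathcal G$. By the ergodic theorem, the limits
$$A_i=\lim_{r\to\infty}\langle fe^{-iG_i\cdot x}\rangle_r=\lim_{r\to\infty}\frac1{\rho_0|B_r|}\sum_{x\in X\cap B_r}e^{-iG_i\cdot x},\qquad i=1,2,$$
exist almost surely, and $\mathbb E|A_i|^2$ is the mass of the atom at $G_i$. They are tail measurable, and translation by $y$ multiplies $A_i$ by $e^{-iG_i\cdot y}$. By ergodicity, $|A_i|$ is a constant, and it is at least $1-C\sqrt\varepsilon$.

The vectors $G_1,G_2$ generate the reciprocal lattice. So the equations $A_i=|A_i|e^{-iG_i\cdot y(X)}$ define a tail variable $y(X)\in\mathbb R^2/\Gamma$. It is translation covariant, and hence uniformly distributed.

The conditional laws of $\nu$ given $y(X)=y$ are Gibbs states. By covariance and Fubini's theorem, for almost every $y$ this law is the translate by $y$ of a single $\Gamma$-periodic Gibbs state $\nu_0$. Under $\nu_0$, we have $A_1,A_2>0$ almost surely. A translation outside $\Gamma$ changes at least one of these phases. This proves statement 1. Any rotation preserving $\nu_0$ also preserves $\nu$, which gives statement 3.

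**Localization.** Let $V$ be the Voronoi cell of $0$ in $\Gamma$. By periodicity,
$$\mathbb E_{\nu_0}|X\cap V|=\rho/\rho_0,\qquad\mathbb E_{\nu_0}\sum_{x\in X\cap V}\cos(G_i\cdot x)=|A_i| .$$
On $V$ we have $|x|^2\lesssim2-\cos(G_1\cdot x)-\cos(G_2\cdot x)$. Therefore
$$\mathbb E_{\nu_0}\sum_{x\in X\cap V}|x|^2\lesssim\sqrt\varepsilon+|\rho-\rho_0| .$$
By Lemma 6, the right side is arbitrarily small when $\varepsilon$ and then $\kappa_0$ are small. The hard core allows at most one particle in $B_\varsigma$, so Markov's inequality gives statement 2. ∎

## References

1. X. Blanc, M. Lewin, The crystallization conjecture: a review, *EMS Surv. Math. Sci.* 2 (2015).
2. P. Buttà, J. L. Lebowitz, Local mean field models of uniform to nonuniform density fluid–crystal transitions, *J. Phys. Chem. B* 109 (2005).
3. R. Heitmann, C. Radin, The ground state for sticky disks, *J. Stat. Phys.* 22 (1980).
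4. F. Theil, A proof of crystallization in two dimensions, *Comm. Math. Phys.* 262 (2006).
5. C. B. Muratov, T. M. Simon, Wigner crystallization in the plane, arXiv:2612.00414.
6. M. Heydenreich, F. Merkl, S. Rolles, Spontaneous breaking of rotational symmetry in the presence of defects, *Electron. J. Probab.* 19 (2014).
7. S. Aumann, Spontaneous breaking of rotational symmetry with arbitrary defects and a rigidity estimate, arXiv:1408.5375.
8. R. Bauerschmidt, D. Conache, M. Heydenreich, F. Merkl, S. Rolles, Dislocation lines in three-dimensional solids at low temperature, *Ann. Henri Poincaré* 20 (2019).
9. A. Giuliani, F. Theil, Long range order in atomistic models for solids, *J. Eur. Math. Soc.* 24 (2022).
10. H. Kunz, The one-dimensional classical electron gas, *Ann. Phys.* 85 (1974).
11. M. Aizenman, S. Jansen, P. Jung, Symmetry breaking in quasi-1D Coulomb systems, *Ann. Henri Poincaré* 11 (2010).
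12. R. B. Israel, Existence of phase transitions for long-range interactions, *Comm. Math. Phys.* 43 (1975).
13. J. L. Lebowitz, A. Mazel, E. Presutti, Liquid–vapor phase transitions for systems with finite-range interactions, *J. Stat. Phys.* 94 (1999).
14. Q. He, I. Jauslin, J. L. Lebowitz, R. Peled, Liquid–vapor transition in a model of a continuum particle system with finite-range modified Kac pair potential, preprint (2025).
15. L. Bowen, M. Michelen, W. Perkins, A phase transition for the hard sphere model on the hyperbolic plane, arXiv:2607.23873.
16. OpenAI, A radial continuum phase transition with algebraic decay, and A continuum temperature singularity for a radial pair potential, preprints (2026), github.com/openai/math.
17. D. Ruelle, Superstable interactions in classical statistical mechanics, *Comm. Math. Phys.* 18 (1970).
18. J. Fröhlich, C.-E. Pfister, On the absence of spontaneous symmetry breaking and of crystalline ordering in two-dimensional systems, *Comm. Math. Phys.* 81 (1981).
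19. T. Richthammer, Translation-invariance of two-dimensional Gibbsian point processes, *Comm. Math. Phys.* 274 (2007).
20. G. Friesecke, R. D. James, S. Müller, A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity, *Comm. Pure Appl. Math.* 55 (2002).
21. A. Sütő, Crystalline ground states for classical particles, *Phys. Rev. Lett.* 95 (2005).
22. S. Alexander, J. McTague, Should all crystals be bcc?, *Phys. Rev. Lett.* 41 (1978).
23. L. Grafakos, *Classical Fourier Analysis*, 3rd ed., Springer (2014); A. P. Calderón, A. Torchinsky, Parabolic maximal functions associated with a distribution II, *Adv. Math.* 24 (1977).
24. H.-O. Georgii, The equivalence of ensembles for classical systems of particles, *J. Stat. Phys.* 80 (1995).
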